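\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newcommand{\e}{\epsilon}
\newcommand{\expect}{\mathbf{E}}
\newcommand{\Str}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{\Large Tight space bounds for single pass sparsification with edge deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the space needed to construct an $\e$-cut sparsifier in one pass over a dynamic graph stream, both for constant $\e$ and for small $\e$. It is $\Theta(n\log^3 n)$ bits for constant $\e$, the same as for a spanning forest. It is $\Theta(n\log^2 n/\e^2)$ bits for $n^{-0.49}\le\e\le\log^{-c}n$, where $c$ is a constant. Earlier upper and lower bounds were polylogarithmic factors apart. Our first algorithm uses $O(n\log^3 n/\e^2)$ bits for every $\e$, with $\tilde O(1)$ update time and $\tilde O(n/\e^2)$ recovery time. Our second algorithm saves a further logarithm for small $\e$ by sampling below the usual rate and correcting the weights with an exact linear sketch. We prove a matching lower bound for this range.
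\end{abstract}

\section{Introduction}

This paper concerns the space complexity of cut sparsification on dynamic graph streams. Bencz\'ur and Karger \cite{BK96} showed that every graph on $n$ vertices has a reweighted subgraph with $O(n\log n/\e^2)$ edges that preserves all cuts up to a factor $1\pm\e$. Batson, Spielman and Srivastava \cite{BSS12} reduced the number of edges to $O(n/\e^2)$.

Ahn and Guha \cite{AG09} constructed sparsifiers in one pass over a stream of insertions. Deletions became tractable with the graph sketches of Ahn, Guha and McGregor \cite{AGM12a}. Single-pass algorithms using $\tilde O(n/\e^2)$ space were then given by the same authors \cite{AGM12b} and by Goel, Kapralov and Post \cite{GKP12}. The latter algorithm takes $\tilde O(1/\e^2)$ time per update and returns $O(n\log^3 n/\e^2)$ edges in time $\tilde O(n/\e^2)$. The bound $\tilde O(n/\e^2)$ has since been extended to spectral sparsifiers \cite{KLMMS14}, also with near-linear recovery time \cite{KMM20}. Very recently Lin, Mirrokni and Woodruff \cite{LMW26}, improving on \cite{CKL22}, extended it to cut sparsifiers under arbitrary weight updates. These extensions do not aim at the optimal logarithmic factors. The smallest explicit bound we know of is $O(n\log^5n+n\log^4n/\e^2)$, not counting the random bits \cite{AGM12b}.

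Two lower bounds are known. Nelson and Yu \cite{NY19} proved that finding a spanning forest in a dynamic stream takes $\Omega(n\log^3n)$ bits, and every sparsifier contains a spanning forest. Carlson, Kolla, Srivastava and Trevisan \cite{CKST19} proved that merely storing all cut values takes $\Omega(n\log n/\e^2)$ bits when $\e=\omega(n^{-1/4})$. We show that the first bound is tight for constant $\e$, and that for small $\e$ deletions cost exactly one more logarithm than the second.

\paragraph{Our results:} The input is a simple unweighted graph, given by a stream of insertions and deletions that is fixed in advance. Space means the number of bits used while reading the stream, including all random seeds. The scratch memory of the recovery procedure is bounded only by its running time. We assume $n^{-1/2}\le\e<1$, since for smaller $\e$ one can store the adjacency matrix.

\begin{theorem}\label{thm:main}
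An $\e$-cut sparsifier can be constructed with high probability in a single pass over a dynamic stream with either of the following guarantees.
\begin{enumerate}
\item[(a)] The space is $O(n\log^3n/\e^2)$ bits, an update takes $\tilde O(1)$ time, recovery takes $\tilde O(n/\e^2)$ time, and the sparsifier has $O(n\log n/\e^2)$ edges.
\item[(b)] The space is $O(n\log^2n/\e^2)+n\log^{O(1)}n$ bits, updates and recovery take polynomial time, and the sparsifier has $O(n/\e^2)$ edges.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lb}
Let $n^{-1/2}\le\e\le1/32$. Suppose that with probability at least $2/3$ the output of a single-pass dynamic streaming algorithm determines all cut values up to a factor $1\pm\e$. Then the algorithm uses $\Omega(n\log^2(2\e^2n)/\e^2)$ bits.
\end{theorem}

Together with \cite{NY19}, these theorems show that the space complexity is $\Theta(n\log^3n)$ for constant $\e$, and $\Theta(n\log^2n/\e^2)$ for $n^{-0.49}\le\e\le\log^{-c}n$. The constant $c$ is large and we do not optimize it. Between the two ranges a gap of $O(\min\{\log n,1/\e^2\})$ remains. The proof of part (a) also gives $k$-edge-connectivity certificates in $O(n\log^2n\,(k+\log n))$ bits (Corollary~\ref{cor:cert}). This closes the gap left open by Sawettamalya and Yu \cite{SY25}.

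Part (a) follows the plan of \cite{GKP12}: estimate connectivities from samples at geometric rates, contract well-connected sets, and remove low-degree nodes by sparse recovery. We use this peeling for the estimation step too, going from the sparsest sample to the densest, so no spanning forest sketches are needed. Decoding samples in this order is also used for hypergraphs in \cite{KPS24}. The difficulty is that contracting sets chosen by a sample might create dense subgraphs, on which peeling stalls. Lemma~\ref{lm:switch} rules this out.

Part (b) samples with oversampling factor $O(1/\e^2)$ in place of $O(\log n/\e^2)$, which in general does not give a sparsifier. We adjust the weights so that the sample nearly agrees with a small exact sketch of the graph. The remaining error is a random matrix whose entries have a small covariance, and the inequalities of \cite{BBvH23,BvH24} bound its norm with no logarithmic loss.

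\paragraph{Organization:} Section~\ref{sec:prelim} collects the results we use. Sections~\ref{sec:fast} and~\ref{sec:small} prove the two parts of Theorem~\ref{thm:main} and can be read independently. Section~\ref{sec:lb} proves Theorem~\ref{thm:lb}.

\section{Sparsification preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be the graph at the time of the query, and let $\delta(S)$ be the set of its edges with exactly one endpoint in $S$. An \emph{$\e$-sparsifier} is a subgraph with nonnegative weights in which every $\delta(S)$ has weight $(1\pm\e)|\delta(S)|$. We write \emph{whp} for probability $1-n^{-d}$, where $d$ is any desired constant. Other constants may depend on $d$. The letter $C$ denotes a sufficiently large constant, and $n$ is assumed large.

For partitions, $P\le Q$ means that $P$ refines $Q$. The multigraph $F/P$ is obtained from $F$ by contracting the parts of $P$ and discarding loops.

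\begin{definition}
A multigraph is \emph{$t$-connected} if all its cuts have at least $t$ edges. Two nodes are \emph{$t$-connected} if every cut separating them has at least $t$ edges. The partition of $F$ into \emph{$t$-strong components}, that is, maximal $t$-connected induced subgraphs, is denoted $\Str(F,t)$. The \emph{strong connectivity} $\kappa_e$ of $e\in E$ is the largest $t$ for which $e$ lies inside a part of $\Str(G,t)$. A multigraph is \emph{$t$-sparse} if any $q\ge1$ nodes span at most $t(q-1)$ edges.
\end{definition}

\begin{lemma}[\cite{BK96}]\label{lm:bk}
A multigraph with no $t$-connected subgraph on two or more nodes is $t$-sparse. In particular $F/\Str(F,t)$ is $t$-sparse. Also $\sum_{e\in E}1/\kappa_e\le n-1$.
\end{lemma}

\begin{theorem}[\cite{BK96}]\label{thm:bk}
Sampling edges independently with probabilities $p_e\ge\min\{1,C\log n/(\e^2\kappa_e)\}$ and weights $1/p_e$ gives an $\e$-sparsifier whp. In particular, a $t$-connected graph sampled at a rate $p$ with $pt\ge4C\log n$ is $(pt/2)$-connected whp.
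\end{theorem}

\begin{theorem}[\cite{FHHP11}]\label{thm:proj}
The \emph{$s$-projection} of a cut is the set of its edges whose endpoints are $s$-connected. For $\alpha\ge1$, the cuts with at most $\alpha s$ edges in a multigraph on at most $n$ nodes have $n^{O(\alpha)}$ distinct $s$-projections.
\end{theorem}

The next two results are used only in Section~\ref{sec:small}. Let $L$ be the Laplacian of $G$.

\begin{theorem}[\cite{KLMMS14}]\label{thm:klmms}
One pass over a dynamic stream, $n\log^{O(1)}n$ bits and polynomial time suffice to find a weighted graph $\tilde G$ whose Laplacian satisfies $L/2\preceq\tilde L\preceq2L$ whp.
\end{theorem}

\begin{theorem}[\cite{Rac02,HHR03,RST14}]\label{thm:tree}
Given a connected weighted graph $\tilde G$ on $V$, one can find in polynomial time, whp, a rooted tree $T$ of height $O(\log n)$ with leaf set $V$ and the following property. For a tree edge $t$ let $C_t$ be the set of leaves below it, and give $t$ the weight $c_t$ of the cut $C_t$ in $\tilde G$. Then every $S\subseteq V$ can be separated from $V\setminus S$ in $T$ by a cut of weight at most $\alpha=\log^{O(1)}n$ times the weight of the cut $S$ in $\tilde G$.
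\end{theorem}

We sample with hash functions of limited independence. A sum of $O(\log n)$-wise independent indicators with mean $\mu$ is $O(\mu+\log n)$ whp \cite{SSS95}. We need two more facts of this kind. The first is a standard use of inclusion--exclusion.

\begin{lemma}\label{lm:tv}
Let $\omega$ be a random set whose membership indicators are $t$-wise independent, and let $\mu=\expect|\omega|\le t/11$. Then $\omega$ is within total variation distance $2^{-t}$ of the fully independent random set with the same marginals $p_e$.
\end{lemma}
\begin{proof}
Fix a set $X$ of size $j<t$. Expand the probability that $X\subseteq\omega$ and no other element is in $\omega$ by inclusion--exclusion. The truncations at orders $t-j-1$ and $t-j$ enclose this probability, and they are the same under both distributions. They differ by at most $(\prod_{e\in X}p_e)\mu^{t-j}/(t-j)!$. Under both distributions $|\omega|\ge t$ has probability at most $\mu^t/t!$. The distance is therefore at most
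$\sum_{j\le t}\frac{\mu^j}{j!}\frac{\mu^{t-j}}{(t-j)!}=(2\mu)^t/t!\le2^{-t}$.
\end{proof}

The second is the matrix inequality of Bandeira, Boedihardjo and van Handel \cite{BBvH23} and Brailovskaya and van Handel \cite{BvH24}. We pass to limited independence through moments, as in \cite{DMVZ20}.

\begin{lemma}\label{lm:matrix}
Let $Z=\sum_eZ_e$, where the $Z_e$ are $(C\log n)$-wise independent symmetric random matrices of dimension $n^{O(1)}$, with $\expect Z_e=0$ and $\|Z_e\|\le R$. Put $\sigma^2=\|\expect Z^2\|$ and $\nu^2=\sup\expect(\tr XZ)^2$, where $X$ ranges over symmetric matrices with $\|X\|_F\le1$. Then whp
\[
\|Z\|=O\big(\sigma+\min\{\sigma,\nu\}\log^{3/2}n+R\log^2n\big).
\]
\end{lemma}
\begin{proof}
Let $B$ be the expression in parentheses, and assume full independence first. Let $Z'$ be the centered Gaussian matrix with the covariance of $Z$. The noncommutative Khintchine inequality gives $\expect\|Z'\|=O(\sigma\sqrt{\log n})$. By \cite[Corollary 2.2]{BBvH23}, also $\expect\|Z'\|=O(\sigma+\sqrt{\sigma\nu}\log^{3/4}n)$. Hence $\expect\|Z'\|=O(B)$. The edge universality theorem of \cite{BvH24} states that for all $x\ge0$, with probability at least $1-n^{O(1)}e^{-x}$,
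\[
\|Z\|\le\expect\|Z'\|+O\big(\min\{\sigma,\nu\}x^{1/2}+R^{1/3}\sigma^{2/3}x^{2/3}+Rx\big).
\]
We have $R^{1/3}\sigma^{2/3}x^{2/3}\le\sigma+Rx^2$. Integrating the tail gives $\expect\tr Z^j\le n^{O(1)}O(B)^j$ for even $j=\Theta(\log n)$. This moment is unchanged under $j$-wise independence, and Markov's inequality completes the proof.
\end{proof}

\section{Sparsification with near-linear recovery time}\label{sec:fast}

In this section we prove Theorem~\ref{thm:main}(a). Fix an integer $s=\Theta(\log n)$ with a sufficiently large constant, and assume that $1/\e$ is a power of two. The algorithm first estimates strong connectivities up to a constant factor and then recovers an independent sample at the rates of Theorem~\ref{thm:bk}. Both steps use the following form of the peeling procedure of \cite{GKP12}.

\begin{lemma}\label{lm:peel}
For $z\ge\log n$ there is a linear sketch of a graph $F$ on $V$, with $O(nz\log n)$ bits and $\tilde O(1)$ update time, with the following property. Let $P$ be a partition such that $F/P$ is $z$-sparse, where $F$ and $P$ are independent of the randomness of the sketch. Given $P$, all edges of $F$ between different parts can be found whp in time $\tilde O(nz)$.
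\end{lemma}
\begin{proof}
We first sketch a set $X$ of vertex pairs, linearly over $\mathbb F_2$. Hash the pairs into $\lceil z/\log n\rceil$ buckets with $O(\log n)$-wise independence. For each bucket store a BCH syndrome of $O(\log^2n)$ bits, from which any set of $O(\log n)$ pairs can be decoded in $\tilde O(1)$ time \cite{DORS08}. Also number the pairs and store $\sum_{e\in X}\zeta^e$, where $\zeta$ is random in a field of characteristic two and size $n^{O(1)}$. If $|X|\le4z$, then whp no bucket overflows and $X$ is decoded. For any fixed $X$, the last sum exposes a wrong decoding whp.

Store this sketch for the set of edges at each vertex, using the same randomness throughout. Summing over a part gives the sketch of its boundary \cite{AGM12a}. In each round, try to decode every remaining part. Remove the parts that are decoded, and subtract their edges from the sketches of the other parts. The remaining parts have average degree below $2z$, so at least half of them are removed in each round. With an error-free decoder, the $O(n\log n)$ sets queried would not depend on the randomness of the sketch, provided we accept only sets of size at most $4z$. A union bound over these sets finishes the proof.
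\end{proof}

\subsection{Estimating strong connectivity}

We use a partition that approximates the strong components and can be computed quickly.

\begin{definition}
For a multigraph $\omega$ on at most $n$ nodes, let $\Pi^0(\omega)$ have a single part. Obtain $\Pi^r(\omega)$ by splitting each part $A$ of $\Pi^{r-1}(\omega)$ into the classes of nodes that are $s$-connected in $\omega[A]$. Let $\Pi(\omega)=\Pi^J(\omega)$, where $J=\lceil\log_2n\rceil+1$.
\end{definition}

The classes of $s$-connected nodes in a multigraph with $m$ edges can be found whp in time $\tilde O((m+n)s^3)$ \cite{HKP07}. So $\Pi(\omega)$ can be computed in near-linear time. The next lemma is essentially the analysis of weak edges in \cite{BK96}.

\begin{lemma}\label{lm:sandwich}
One has $\Str(\omega,s)\le\Pi(\omega)\le\Str(\omega,s/4)$. If $P\le\Str(\omega,s)$, then $\Pi(\omega/P)$ induces the same partition of the nodes of $\omega$ as $\Pi(\omega)$.
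\end{lemma}
\begin{proof}
If $A$ contains an $s$-strong component, then no cut of $\omega[A]$ with fewer than $s$ edges splits that component. By induction on $r$ this gives the first inequality and the last claim.

Call a part $U$ of $\Str(\omega,s/4)$ \emph{open} at time $r$ if some edge inside a part of $\Pi^r$ leaves $U$. If $q\ge1$ parts are open, there are fewer than $sq/4$ such edges by Lemma~\ref{lm:bk}. So more than half of the open parts are left by fewer than $s$ of them, and these parts are not open at time $r+1$. Thus no part is open at time $J-1$, and the last round separates different parts $U$.
\end{proof}

The main lemma of this section says that contracting the partition defined by a sample leaves a sparse graph, even when the unsampled edges are counted.

\begin{lemma}\label{lm:switch}
Let $F$ be a multigraph on at most $n$ nodes. Let $\omega$ contain each edge of $F$ independently with probability $p$, where $1/p$ is an integer. Then $F/\Pi(\omega)$ is $(129s/p)$-sparse whp.
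\end{lemma}
\begin{proof}
Put $g=64/p$. For $r\le J$ and $q\ge2$, call $\omega$ \emph{$(r,q)$-bad} if some part $A$ of $\Pi^{r-1}(\omega)$ contains parts $Y_1,\dots,Y_q$ of $\Pi^r(\omega)$ such that $F-\omega$ contains $gs$ edge-disjoint spanning trees on the contracted nodes $Y_1,\dots,Y_q$.

Suppose that $\omega$ is not bad for any $(r,q)$. Consider a $t$-connected subgraph of $F/\Pi(\omega)$ on at least two nodes. Take the first $r$ for which it is not inside one part of $\Pi^r$. Contracting by $\Pi^r$ turns it into a $t$-connected graph on two or more parts of $\Pi^r$, all inside one part of $\Pi^{r-1}$. For a subgraph of $\omega$ and $t=s$, this contradicts the definition of $\Pi^r$. For a subgraph of $F-\omega$ and $t=2gs$, it makes $\omega$ bad, by the Nash-Williams--Tutte theorem. By Lemma~\ref{lm:bk}, $F/\Pi(\omega)$ is therefore $(s+2gs)$-sparse, as required.

Now fix $(r,q)$ and put $m=s(q-1)$. We show that $\omega$ is $(r,q)$-bad with probability at most $2^{-m}$. Summing over $r$ and $q$ then proves the lemma.

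For each bad $\omega$ fix a witness, and split its trees into $s$ groups of $g$. The union of a group has at least $g^{q-1}$ spanning trees. Indeed, its reduced Laplacian is a sum of $g$ positive definite matrices of order $q-1$ and determinant one, so Minkowski's determinant inequality applies. Choosing one spanning tree from the union of each group gives at least $g^m$ different sets $X$ of $m$ unsampled edges. For each of them, the outcome $\omega'=\omega\cup X$ is at least $p^m$ times as likely as $\omega$.

We claim that a given $\omega'$ arises from at most $2^{5m}$ pairs $(\omega,X)$. Three observations are needed.
\begin{enumerate}
\item $\Pi^j(\omega')=\Pi^j(\omega)$ for $j<r$. This follows by induction on $j$: the cuts with fewer than $s$ edges in round $j$ do not split $A$, so they do not meet $X$, and the other cuts can only grow. Hence $A$ is one of the at most $n$ parts of $\Pi^{r-1}(\omega')$.
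\item All nodes of $Y_1\cup\dots\cup Y_q$ are $s$-connected in $\omega'[A]$. A cut separating two of them either splits some $Y_j$ or meets all $s$ trees in $X$.
\item Some $q-1$ cuts of $\omega[A]$, each with fewer than $s$ edges, separate the $Y_j$ pairwise. Let $A_j$ consist of the nodes of $A$ that are on the side of $Y_j$ in all these cuts. The sets $A_j$ are disjoint, so the sizes of the cuts $A_j$ sum to at most $2m$ in $\omega[A]$ and at most $4m$ in $\omega'[A]$.
\end{enumerate}
By the last two observations, $X$ lies in the union of the $s$-projections of the cuts $A_j$ in $\omega'[A]$. Let $\alpha_j$ be the size of the $j$-th cut divided by $s$ and rounded up. These are positive integers with sum at most $5q$, so there are at most $2^{5q}$ choices for them. By Theorem~\ref{thm:proj}, there are $n^{O(q)}\le2^m$ choices for $A$, the $\alpha_j$ and the projections together. The union of the projections has at most $2^{4m}$ subsets. This proves the claim.

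Summing the probability of $\omega'$ over all pairs $(\omega,X)$ gives $\Pr[\omega\text{ is }(r,q)\text{-bad}]\cdot(gp)^m\le2^{5m}$, and $gp=2^6$.
\end{proof}

Let $I=\lceil\log_{16}n\rceil$. For $0\le i\le I$ let $G_i$ be a sample of $G$ at rate $16^{-i}$. It is defined by a $44sn$-wise independent hash function on vertex pairs, chosen independently for each $i$. Put $t_i=16^is$ and $P_i=\Pi(G_i)$.

\begin{lemma}\label{lm:levels}
Whp, for every $i$, the graph $G/P_i$ is $129t_i$-sparse and
\[
\Str(G,2t_i)\le\Str(G_i,s)\le P_i\le\Str(G,t_i/8).
\]
\end{lemma}
\begin{proof}
Let $F=G/\Str(G,2t_i)$. In each $2t_i$-strong component fix a minimal $2t_i$-connected spanning subgraph, which has at most $2t_i$ edges per vertex. These subgraphs and $F$ have at most $4t_in$ edges in total, of which at most $4sn$ are sampled in expectation. The events below concern only these edges, so by Lemma~\ref{lm:tv} we may assume full independence.

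The spanning subgraphs are $s$-connected in $G_i$ whp by Theorem~\ref{thm:bk}. This gives the first inequality. Lemma~\ref{lm:sandwich} gives the second, and shows that $P_i$ is induced by $\Pi(F\cap G_i)$. Sparsity then follows from Lemma~\ref{lm:switch}.

Finally, $\Str(G,t_i/8)$ is obtained by recursively splitting $G$ along at most $n-1$ cuts, each with fewer than $t_i/8$ edges. All these edges belong to $F$. Whp each of the cuts keeps fewer than $s/4$ edges in $G_i$, and then none of them splits an $(s/4)$-strong component of $G_i$. Hence $P_i\le\Str(G_i,s/4)\le\Str(G,t_i/8)$.
\end{proof}

Since $t_{i+1}/8=2t_i$, we have $P_{i+1}\le\Str(G_i,s)\le P_i$. Also $P_I$ consists of singletons. Define the \emph{level} of an edge $e$ as the least $i$ for which $P_i$ separates its endpoints. An edge of level $i$ satisfies
\begin{equation}\label{eq:level}
\kappa_e<2t_i,\qquad\text{and}\qquad\kappa_e\ge t_i/128\ \text{ if }i\ge1.
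\end{equation}

\subsection{Recovering the edge samples}

Let $G^*_i$ be a sample of $G$ at rate $p_i=\min\{1,16^{-i}/\e^2\}$. All these samples are defined by thresholding one further hash function, which is $(22sn/\e^2)$-wise independent. We keep the sketch of Lemma~\ref{lm:peel} for each $G_i$ with $z=Cs$, and for each $G_i^*$ with $z=Cs/\e^2$.

\begin{algorithm}[H]
\caption{RECOVER}\label{alg:fast}
\begin{algorithmic}[1]
\STATE Let $P_I$ be the partition into singletons.
\FOR{$i=I-1$ down to $0$}
\STATE Recover $G_i/P_{i+1}$ and compute $P_i$ from $\Pi(G_i/P_{i+1})$.
\ENDFOR
\FOR{$i=0$ to $I$}
\STATE Recover $G^*_i/P_i$ and output its edges of level $i$ with weight $1/p_i$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}
Whp Algorithm~\ref{alg:fast} outputs an $\e$-sparsifier with $O(n\log n/\e^2)$ edges.
\end{theorem}
\begin{proof}
The nodes of a $t$-sparse multigraph can be ordered so that each has at most $2t$ edges to later nodes. Hence a sample at rate $p$, chosen independently of the multigraph, is $O(pt+\log n)$-sparse whp. The sample $G_i$ is independent of $P_{i+1}=\Pi(G_{i+1})$, and $G_i^*$ is independent of all the partitions. By Lemma~\ref{lm:levels}, $G_i/P_{i+1}$ is $O(s)$-sparse and $G_i^*/P_i$ is $O(s/\e^2)$-sparse whp. So all recoveries succeed by Lemma~\ref{lm:peel}, and the computed partitions are correct by Lemma~\ref{lm:sandwich}.

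Condition on the partitions. By \eqref{eq:level}, an edge $e$ is output with probability between $\min\{1,s/(128\e^2\kappa_e)\}$ and $2s/(\e^2\kappa_e)$. By Lemma~\ref{lm:bk} the expected size of the output is at most $2sn/\e^2$. Lemma~\ref{lm:tv} lets us treat the choices as fully independent. Theorem~\ref{thm:bk} and a Chernoff bound now apply.
\end{proof}

\begin{corollary}\label{cor:cert}
For any $k\le n$, one pass and $O(n\log^2n\,(k+\log n))$ bits suffice to find whp, in polynomial time, a subgraph that contains at least $\min\{k,|\delta(S)|\}$ edges of every cut $\delta(S)$.
\end{corollary}
\begin{proof}
Run the first loop with $s=\max\{4k,\lceil C\log n\rceil\}$. Its correctness used only a lower bound on $s$, and its sketches and seeds take $O(sn\log^2n)$ bits. Output all recovered edges. Consider a cut containing fewer than $k$ of them. If it splits no part of $P_{i+1}$, then all its edges in $G_i$ were recovered. So it has fewer than $s/4$ edges in $G_i$ and splits no part of $P_i$. By downward induction, all its edges in $G_0=G$ were recovered.
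\end{proof}

\subsection{Space and runtime}

There are $O(\log n)$ sketches of $O(sn\log n/\e^2)$ bits each. A $t$-wise independent hash function is a random polynomial of degree less than $t$ over a binary field of size $n^{O(1)}$, and takes $O(t\log n)$ bits. So the sketches and seeds take $O(n\log^3n/\e^2)$ bits in total.

To evaluate such a function quickly, buffer $t$ updates and use fast multipoint evaluation. This takes $\tilde O(t)$ time and $O(t\log^2n)$ bits of workspace, which is within the bound since $t=O(sn/\e^2)$. The functions defining the $G_i$ share a buffer and are evaluated one after another. Processing a full buffer while the next one fills gives $\tilde O(1)$ time per update. A query empties the buffers, applies Lemma~\ref{lm:peel} $O(\log n)$ times, and computes $\Pi$ on $O(\log n)$ multigraphs with $O(sn)$ edges. This takes $\tilde O(n/\e^2)$ time, and Theorem~\ref{thm:main}(a) follows.

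\section{Sparsification with corrected weights}\label{sec:small}

In this section we prove Theorem~\ref{thm:main}(b). As in \cite{AGM12b}, a coarse sparsifier tells us the sampling rates and the cuts at which to look for sampled edges.

Let $\tilde G$ be given by Theorem~\ref{thm:klmms}. It has the same connected components as $G$. The recovery procedure treats them separately, so we assume that $G$ is connected. Let $T$, $C_t$, $c_t$ and $\alpha$ be given by Theorem~\ref{thm:tree}, with nodes that have a single child suppressed. Then $T$ has at most $2n$ nodes and $|\delta(C_t)|\le2c_t$. For a vertex pair $e$ let $T_e$ be the set of tree edges on the path between its endpoints. Let $h=\Theta(\log n)$ bound the number of edges on any path in $T$, and put
\[
\Lambda=\lceil\alpha^2h^2\log^3n\rceil,\qquad k=\max\{\lceil C/\e^2\rceil,\Lambda^{10}\}.
\]
Besides the sketch for $\tilde G$ we keep the following, with independent randomness.

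\begin{enumerate}
\item \emph{The exact sketch.} Store random vectors $g_v\in\{\pm r^{-1/2}\}^r$ for $v\in V$, where $r=O(\Lambda^8\log n)$ is a perfect square. Whp $|\ip{g_u}{g_v}|\le\Lambda^{-4}$ for all $u\ne v$. For each $v$ maintain $\sum_{w:\{v,w\}\in E}(g_v-g_w)$.
\item \emph{The sample sketch}, in two independent copies. Store independent uniform elements $a_v$, $v\in V$, of a field of sufficiently large size $n^{O(1)}$. Store an $O(\log n)$-wise independent hash function $\psi$ from vertex pairs to $[0,1)$, with $O(\log n)$ bits of precision. For each $v$, each $0\le j\le\log_2n+2$ and each $0\le i\le170k$ maintain
\[
\sum_{w:\ \{v,w\}\in E,\ \psi(\{v,w\})<2^{-j}}a_w^{\,i}.
\]
\end{enumerate}
The total space is $O(nk\log^2n)+n\log^{O(1)}n$ bits, as required. From now on we condition on good outcomes of $\tilde G$, $T$ and the vectors $g_v$.

\subsection{Choosing sampling rates}

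For $e=\{u,w\}$ with $u\in C_t$ and $w\notin C_t$, write $g_{e,t}=g_u-g_w$. Summing the exact sketch over $C_t$ gives $y_t=\sum_{e\in\delta(C_t)}g_{e,t}$. Let $g_v^t=g_v$ if $v\in C_t$, and $g_v^t=-g_v$ otherwise. For all $v\in V$ and $e\in\delta(C_t)$,
\begin{equation}\label{eq:incoherent}
\big|\ip{g_v^t}{g_{e,t}}-\one[v\in e]\big|\le2\Lambda^{-4}.
\end{equation}
So $\ip{g_v^t}{y_t}$ is within $c_t/\Lambda$ of the number of edges of $\delta(C_t)$ at $v$. Let $U_t=\{v:\ip{g_v^t}{y_t}\ge2c_t/\Lambda\}$. Then $|U_t|\le4\Lambda$, and every vertex outside $U_t$ meets at most $3c_t/\Lambda$ edges of $\delta(C_t)$.

Let $L_T$ be the Laplacian of $T$ with weights $c_t$, and let $D=\tilde L+L_T/\alpha$. All matrices here are indexed by the nodes of $T$. Adding the tree lowers effective resistances while changing cuts by only a constant factor; this is the idea of the shortcut matrices of Anari and Oveis Gharan \cite{AO15}. For a pair $e=\{u,v\}$ let $b_e=\chi_u-\chi_v$, where $\chi$ denotes a standard basis vector, and define
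\begin{align*}
\rho_e&=1/(b_e^\top D^+b_e)=\min\{x^\top Dx:\ x_u=1,\ x_v=0\},\\
m_e&=\min\big(\{\rho_e\}\cup\{c_t/\Lambda:\ t\in T_e,\ e\cap U_t=\emptyset\}\big).
\end{align*}
The sampling rate $p_e$ is $\min\{1,k/m_e\}$, rounded up to a power of two.

For $t\in T_e$, taking $x$ to be the indicator of the side of $T-t$ that contains $u$ gives $\rho_e\le2c_t$. The tree edge at a leaf has $c_t\le2n$, so every rate $p_e$ is among those sketched. If $p_e<1$ and $t\in T_e$, then
\begin{equation}\label{eq:rates}
1/p_e\le\rho_e/k\le2c_t/k,\qquad\text{and}\qquad1/p_e\le c_t/(k\Lambda)\ \text{ if }e\cap U_t=\emptyset.
\end{equation}

\begin{lemma}\label{lm:cut}
For every pair $e=\{u,v\}$ we can compute a set $S$ separating $u$ from $v$ such that $|\delta(S)|\le18\Lambda m_e$, and each of $u,v$ meets at most $18m_e$ edges of $\delta(S)$.
\end{lemma}
\begin{proof}
If $m_e=c_t/\Lambda$ with $t\in T_e$ and $e\cap U_t=\emptyset$, take $S=C_t$. Otherwise $m_e=\rho_e$. Let $x$ attain the minimum defining $\rho_e$. Delete the tree edges along which $x$ changes by at least $1/(3h)$. Their total weight is at most $9h^2\alpha\rho_e$. On each remaining component, $x$ varies by less than $1/3$. Let $S$ consist of the leaves in those components that contain a node of value at least $2/3$.

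An edge of $\delta(S)$ lies in $\delta(C_t)$ for some deleted $t$, so $|\delta(S)|\le18h^2\alpha\rho_e$. We have $x>1/3$ on $S$ and $x<2/3$ on $V\setminus S$. Thus $u\in S$ and $v\notin S$, and $x$ changes by more than $1/3$ along every edge of $\delta(S)$ at $u$ or $v$. There are at most $9x^\top Lx\le18\rho_e$ such edges.
\end{proof}

\subsection{Recovering the edge samples}

The cut in Lemma~\ref{lm:cut} may contain about $k\Lambda$ sampled edges, while a vertex stores only $O(k)$ field elements per rate. However, the sketches of the vertices in a set combine into $\Theta(k^2)$ measurements of its boundary. The product bucketing of Liu, Nguyen, Shah and Woodruff \cite{LNSW26} exploits a similar quadratic gain. We decode by a linear-algebraic test like the one used for Reed--Muller codes in \cite{SSV16}.

\begin{lemma}\label{lm:decode}
The set $\{e\in E:\psi(e)<p_e\}$ can be recovered whp in polynomial time.
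\end{lemma}
\begin{proof}
We test each pair $e=\{u,v\}$ separately. Take $S$ from Lemma~\ref{lm:cut}, and call an edge \emph{sampled} if its hash value is below $p_e$. We have $p_e\le2k/m_e$. By the scalar case of Lemma~\ref{lm:matrix}, whp $\delta(S)$ has at most $72k\Lambda$ sampled edges, with at most $72k$ at each of $u$ and $v$. Let $\Omega$ contain both orientations of each sampled edge of $\delta(S)$.

For a polynomial $P(X,Y)$ of degree at most $170k$ in each variable, the sketch determines
\[
\Psi(P)=\sum_{w\in S}\ \sum_{w':\,\{w,w'\}\text{ sampled}}\big(P(a_w,a_{w'})-P(a_{w'},a_w)\big)=\sum_{(w,w')\in\Omega}\pm P(a_w,a_{w'}).
\]
The second equality holds because edges inside $S$ cancel.

We claim that whp some polynomial $P^*$, of degree at most $85k$ in each variable, equals $1$ at $(a_u,a_v)$ and vanishes at $(a_w,a_{w'})$ for all $(w,w')\in\Omega\setminus\{(u,v)\}$. Since $|\Omega|\le144k^2$, there is a nonzero $P_0$ of degree at most $12k$ in each variable that vanishes on the pairs of $\Omega$ involving neither $u$ nor $v$. It can be chosen without looking at $a_u$ and $a_v$. By the Schwartz--Zippel lemma, $P_0(a_u,a_v)\ne0$ whp. Whp the elements $a_w$ are also distinct. Then we can take for $P^*$ a scalar multiple of
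\[
P_0(X,Y)\,(X-a_v)(Y-a_u)\prod_{(u,w)\in\Omega,\ w\ne v}(Y-a_w)\prod_{(w,v)\in\Omega,\ w\ne u}(X-a_w).
\]

Now test whether there is a $Q$ such that $\Psi(PQ)=P(a_u,a_v)$ for all $P$, where $P$ and $Q$ have degree at most $85k$ in each variable. This is a linear system in the coefficients of $Q$. If $(u,v)\in\Omega$, one of $\pm P^*$ solves it. Otherwise the equation for $P=P^*$ reads $0=1$.
\end{proof}

\subsection{Correcting the weights}

The edges with $p_e=1$ are all recovered, and we give them weight $w_e=1$. Let $E^\circ$ be the set of the other edges. Let $H,H'\subseteq E^\circ$ be the samples recovered from the two copies of the sample sketch. In the rest of this section, sums over $e$ range over $E^\circ$ unless stated otherwise. Put
\[
\xi_e=\one[e\in H]/p_e-1,\qquad\xi'_e=\one[e\in H']/p_e-1.
\]
These variables have mean zero, and both their absolute value and their variance are at most $1/p_e$. Define the vectors
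\[
\phi_e=\sum_{t\in T_e}\chi_t\otimes g_{e,t}/c_t\in\mathbb R^{E(T)}\otimes\mathbb R^r.
\]
We know $\sum_e\phi_e$ exactly, from the vectors $y_t$ and the edges with $p_e=1$. So we know the error $\sum_e\xi_e\phi_e$ that $H$ makes on this sum. We cancel most of it with small weights on $H'$. This is a regularized form of the calibration estimator of survey sampling \cite{DS92}. Let $\lambda=1/(k\Lambda^7)$ and $\theta=1/\lceil\log n\rceil^2$.

\begin{algorithm}[H]
\caption{REWEIGHT}\label{alg:small}
\begin{algorithmic}[1]
\STATE $N\leftarrow\lambda I+\sum_{e\in H'}\phi_e\phi_e^\top/p_e^2$
\STATE $\zeta\leftarrow N^{-1}\sum_e\xi_e\phi_e$
\STATE Give each $e\in H\cup H'$ the weight
$w_e=\dfrac{\one[e\in H]}{p_e}(1-\theta)+\dfrac{\one[e\in H']}{p_e}\Big(\theta-(1-\theta)\dfrac{\ip{\phi_e}{\zeta}}{p_e}\Big)$.
\end{algorithmic}
\end{algorithm}

The remaining edges get weight zero. For the analysis define
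\[
A_e=D^{+/2}b_eb_e^\top D^{+/2},\qquad
B_e=A_e-\sum_{e'\in H'}\frac{\phi_{e'}^\top N^{-1}\phi_e}{p_{e'}^2}A_{e'},\qquad
M=\sum_e\phi_e\phi_e^\top/p_e.
\]
Substituting the weights gives
\begin{equation}\label{eq:error}
\sum_{e\in E}(w_e-1)A_e=(1-\theta)\sum_e\xi_eB_e+\theta\sum_e\xi_e'A_e.
\end{equation}
Since $\|A_e\|=1/\rho_e$ and $L\preceq2D$, the bounds \eqref{eq:rates} give, for $e\in E^\circ$,
\begin{equation}\label{eq:basic}
\frac{\|A_e\|}{p_e}\le\frac1k,\qquad\sum_eA_e\preceq2I,\qquad\frac{\|\phi_e\|^2}{\lambda p_e^2}\le\frac{16h}{\lambda k^2}\le\Lambda^{-2}.
\end{equation}

The next two lemmas concern $H'$ alone.

\begin{lemma}\label{lm:good}
Whp $\|\sum_e\xi'_eA_e\|=O(k^{-1/2}\log^{3/2}n)$, $\ \sum_{e\in H'}A_e^2/p_e^2\preceq(3/k)I$, and $M\preceq2N$.
\end{lemma}
\begin{proof}
The first claim is Lemma~\ref{lm:matrix} with $\sigma^2\le2/k$ and $R=1/k$. It implies $\sum_{e\in H'}A_e/p_e\preceq3I$, which gives the second. For the third, apply Lemma~\ref{lm:matrix} to
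\[
(M+\lambda I)^{-1/2}\Big(\sum_e\xi'_e\phi_e\phi_e^\top/p_e\Big)(M+\lambda I)^{-1/2}.
\]
By \eqref{eq:basic}, both $\sigma^2$ and $R$ are at most $\Lambda^{-2}$. So this matrix has norm at most $1/2$ whp, and then $N\succeq(M+\lambda I)/2$.
\end{proof}

The following lemma is the key step. It says that every linear function of the matrices $A_e$ is close to a linear function of the vectors $\phi_e$. Let $\mu(e)=1/p_e+\one[e\in H']/p_e^2$, and extend $\mu$ additively to subsets of $E^\circ$.

\begin{lemma}\label{lm:approx}
Whp, for every symmetric $X$ with $\|X\|_F\le1$ there is a vector $\beta$ such that
\[
\sum_e\mu(e)\big(\tr XA_e-\ip{\phi_e}{\beta}\big)^2+\lambda\|\beta\|^2=O\Big(\frac1{k\log^3n}\Big).
\]
\end{lemma}
\begin{proof}
We write $\tr XA_e$ in terms of pairs of tree edges, keep the part that is concentrated on a few stars, and express each star using \eqref{eq:incoherent}.

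Let $E_t=E^\circ\cap\delta(C_t)$ and $E_{tt'}=E_t\cap E_{t'}$, where $t=t'$ is allowed. Orient each tree edge $t$ towards the root and let $b_t$ be its signed incidence vector. Then $b_e=\sum_{t\in T_e}\pm b_t$. The product of the signs of $t$ and $t'$ in this sum is $+1$ if $C_t,C_{t'}$ are nested and $-1$ if they are disjoint, so it does not depend on $e$. The matrix $K$ with columns $\sqrt{c_t/\alpha}\,D^{+/2}b_t$ has norm at most one, because $L_T/\alpha\preceq D$. Absorbing the signs into the entries of $K^\top XK$, we obtain numbers $Y_{tt'}$ with
\begin{equation}\label{eq:expand}
\tr XA_e=\alpha\sum_{t,t'}\frac{Y_{tt'}}{\sqrt{c_tc_{t'}}}\one[e\in E_{tt'}],\qquad\sum_{t,t'}Y_{tt'}^2\le1.
\end{equation}

Call a triple $(t,t',u)$ \emph{heavy} if the vertex $u$ meets at least $\max\{c_t,c_{t'}\}/\Lambda^2$ edges of $E_{tt'}$. Recall that $|E_t|\le2c_t$ and that an edge lies in at most $h$ sets $E_{t}$. It follows that
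\begin{enumerate}
\item[(i)] an ordered pair $(t,t')$ is in at most $4\Lambda^2$ heavy triples;
\item[(ii)] a tree edge is in at most $8h\Lambda^2$ heavy triples;
\item[(iii)] in a heavy triple, $c_t$ and $c_{t'}$ differ by a factor of at most $2\Lambda^2$.
\end{enumerate}
Define
\[
f(e)=\alpha\sum_{(t,t',u)\text{ heavy}}\frac{Y_{tt'}}{\sqrt{c_tc_{t'}}}\one[e\in E_{tt'},\ u\in e].
\]

\emph{The function $f$ is close to $\tr XA_e$.} Let $F_{tt'}$ be the set of edges in $E_{tt'}$ that have zero or two endpoints $u$ with $(t,t',u)$ heavy. Suppose that $c_t\le c_{t'}$; the other case is symmetric. An edge of $F_{tt'}$ either avoids $U_t$, or meets $U_t$ and has no heavy endpoint, or has two heavy endpoints. There are at most $2c_t$ edges of the first kind and $4\Lambda\cdot c_{t'}/\Lambda^2$ of the second. Since $G$ is simple, (i) shows that there are at most $8\Lambda^4$ of the third. By \eqref{eq:rates},
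\[
\sum_{e\in F_{tt'}}\frac1{p_e}\le2c_t\cdot\frac{c_t}{k\Lambda}+\Big(\frac{4c_{t'}}\Lambda+8\Lambda^4\Big)\frac{2c_t}k.
\]
If $F_{tt'}$ is nonempty, then $c_{t'}\ge k/2\ge\Lambda^5$ by \eqref{eq:rates}, so this is $O(c_tc_{t'}/(k\Lambda))$. Also $\sum_{e\in E_t}1/p_e\le4c_t^2/k$.

For any fixed $F\subseteq E_t$, the scalar case of Lemma~\ref{lm:matrix} with $R=4c_t^2/k^2$ gives $\mu(F)=O(\sum_{e\in F}1/p_e+R\log^3n)$ whp. The $O(n^2)$ sets $F_{tt'}$ and $E_t$ depend on neither $X$ nor $H'$. So whp, for all $t,t'$,
\begin{equation}\label{eq:mass}
\mu(F_{tt'})=O\big(c_tc_{t'}/(k\Lambda)\big),\qquad\mu(E_t)=O(c_t^2/k).
\end{equation}
The rest of the proof is deterministic. By \eqref{eq:expand}, $\tr XA_e-f(e)$ is a sum of at most $h^2$ terms $\pm\alpha Y_{tt'}/\sqrt{c_tc_{t'}}$, one for each pair with $e\in F_{tt'}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:first}
\sum_e\mu(e)\big(\tr XA_e-f(e)\big)^2\le\alpha^2h^2\sum_{t,t'}\frac{Y_{tt'}^2\,\mu(F_{tt'})}{c_tc_{t'}}=O\Big(\frac{\alpha^2h^2}{k\Lambda}\Big).
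\end{equation}

\emph{The function $f$ is close to a linear function of $\phi_e$.} In a heavy triple, $t$ and $t'$ lie on a common path starting at the leaf $u$. Assign the triple to the one of them, $\tau$, that is farther from $u$. An edge at $u$ then lies in $E_{tt'}$ if and only if it lies in $E_\tau$. Summing over the triples assigned to $\tau$, put
\[
\beta_\tau=\alpha\sum\frac{c_\tau Y_{tt'}}{\sqrt{c_tc_{t'}}}\,g_u^\tau,\qquad z_\tau=\sum\frac{c_\tau|Y_{tt'}|}{\sqrt{c_tc_{t'}}},
\]
and let $\beta=\sum_\tau\chi_\tau\otimes\beta_\tau$. By Cauchy--Schwarz and (ii), (iii), (i) in turn,
\[
\sum_\tau z_\tau^2\le8h\Lambda^2\cdot2\Lambda^2\cdot4\Lambda^2=64h\Lambda^6.
\]
Hence $\lambda\|\beta\|^2\le64\alpha^2h/(k\Lambda)$. By \eqref{eq:incoherent}, $|f(e)-\ip{\phi_e}{\beta}|\le2\alpha\Lambda^{-4}\sum_{\tau\in T_e}z_\tau/c_\tau$. With \eqref{eq:mass} this gives
\[
\sum_e\mu(e)\big(f(e)-\ip{\phi_e}{\beta}\big)^2\le\frac{4\alpha^2h}{\Lambda^8}\sum_\tau\frac{z_\tau^2\,\mu(E_\tau)}{c_\tau^2}=O\Big(\frac{\alpha^2h^2}{k\Lambda^2}\Big).
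\]
The lemma follows from these bounds, \eqref{eq:first} and the choice of $\Lambda$.
\end{proof}

We can now bound the main term of \eqref{eq:error}. The correction makes the parameter $\nu$ small and keeps $\sigma=O(k^{-1/2})$. Bansal, Jiang and Meka \cite{BJM23} similarly removed directions of large covariance before applying \cite{BBvH23}, in their work on matrix discrepancy.

\begin{lemma}\label{lm:main-term}
Fix $H'$ satisfying Lemmas~\ref{lm:good} and~\ref{lm:approx}. Then whp $\|\sum_e\xi_eB_e\|=O(k^{-1/2})$, and all weights $w_e$ are nonnegative.
\end{lemma}
\begin{proof}
The matrices $B_e$ do not depend on $H$. We estimate the three parameters of Lemma~\ref{lm:matrix}.

\emph{The parameters $\sigma$ and $R$.} Let $\Phi$ have columns $\phi_e/\sqrt{p_e}$ for $e\in E^\circ$, and let $\Phi'$ have columns $\phi_e/p_e$ for $e\in H'$. Put $W=\Phi'^\top N^{-1}\Phi$. Since $\Phi'\Phi'^\top\preceq N$ and $\Phi\Phi^\top=M\preceq2N$, we have $\|W\|^2\le2$. By \eqref{eq:basic}, column $e$ of $W$ has norm at most $\sqrt{p_e}/\Lambda$. Writing $\bar A_{e'}=A_{e'}/p_{e'}$,
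\[
B_e/\sqrt{p_e}=A_e/\sqrt{p_e}-\sum_{e'\in H'}W_{e'e}\bar A_{e'}.
\]
Let $\bar A$ be the block column formed by the $\bar A_{e'}$. By Lemma~\ref{lm:good},
\[
\sum_e\Big(\sum_{e'\in H'}W_{e'e}\bar A_{e'}\Big)^2=\bar A^\top(WW^\top\otimes I)\bar A\preceq\|W\|^2\cdot\frac3k\,I.
\]
Also $\sum_eA_e^2/p_e\preceq(2/k)I$. Thus $\sigma^2\le\|\sum_eB_e^2/p_e\|\le2(2/k+6/k)=16/k$. The same inequality for a single column of $W$ gives $\|B_e\|/p_e\le1/k+\sqrt{3/k}/\Lambda$. Hence $R\log^2n=O(k^{-1/2})$.

\emph{The parameter $\nu$.} Fix a symmetric $X$ with $\|X\|_F\le1$. Then $\tr XB_e=\tr XA_e-\ip{\phi_e}{\hat\beta}$, where $\hat\beta=N^{-1}\sum_{e\in H'}\phi_e\tr(XA_e)/p_e^2$. This vector minimizes
\[
J(\beta)=\sum_{e\in H'}\big(\tr XA_e-\ip{\phi_e}{\beta}\big)^2/p_e^2+\lambda\|\beta\|^2,
\]
and $J(\beta)=J(\hat\beta)+(\beta-\hat\beta)^\top N(\beta-\hat\beta)$. Take $\beta$ from Lemma~\ref{lm:approx}. Since $M\preceq2N$, we have $\sum_e\ip{\phi_e}{\beta-\hat\beta}^2/p_e\le2J(\beta)$. Therefore
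\[
\sum_e\frac{(\tr XB_e)^2}{p_e}\le2\sum_e\frac{(\tr XA_e-\ip{\phi_e}{\beta})^2}{p_e}+4J(\beta)=O\Big(\frac1{k\log^3n}\Big).
\]
So $\nu\log^{3/2}n=O(k^{-1/2})$, and Lemma~\ref{lm:matrix} gives the first claim.

\emph{Nonnegativity.} For $e'\in H'$ we have $\ip{\phi_{e'}}{\zeta}/p_{e'}=\sum_e\xi_e\,\phi_{e'}^\top N^{-1}\phi_e/p_{e'}$. By \eqref{eq:basic} and $M\preceq2N$, each term has absolute value at most $\Lambda^{-2}$, and the variance is at most $2\Lambda^{-2}$. By Lemma~\ref{lm:matrix} the sum is $O(\Lambda^{-1}\log^{3/2}n)\le\theta$ in absolute value whp. Hence $w_{e'}\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By Lemmas~\ref{lm:good} and~\ref{lm:main-term} and the choice of $\theta$, the matrix in \eqref{eq:error} has norm $O(k^{-1/2})$ whp. Let $S\subseteq V$. By Theorem~\ref{thm:tree}, its indicator extends to a $0/1$ vector $x$ on the nodes of $T$ with $x^\top Dx\le2x^\top\tilde Lx\le4|\delta(S)|$. Every $b_e$ lies in the range of $D$, so evaluating the quadratic form \eqref{eq:error} at $D^{1/2}x$ gives
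\[
\Big|\sum_{e\in\delta(S)}(w_e-1)\Big|=O(k^{-1/2})\,x^\top Dx\le\frac\e3|\delta(S)|.
\]
Thus the weights $w_e$ define an $(\e/3)$-sparsifier. The polynomial-time algorithm of \cite{BSS12}, run with accuracy $\e/3$, reduces it to an $\e$-sparsifier with $O(n/\e^2)$ edges. All the earlier steps also take polynomial time.
\end{proof}

\subsection{Weighted graphs}

Suppose that edges have integer weights up to $w_{\max}$, and that each edge is inserted or deleted together with its weight. The reduction in \cite{GKP12}, which runs one copy of the algorithm for each binary digit of the weights, applies to both parts of Theorem~\ref{thm:main}. It multiplies the bounds by $O(\log(2w_{\max}))$. Our algorithms do not cover the arbitrary weight updates of \cite{CKL22,LMW26}.

\section{A space lower bound}\label{sec:lb}

We encode logarithmically many independent graphs at geometrically increasing scales. Deletions expose them one at a time, as in augmented indexing arguments (see e.g.\ \cite{JST11}). At each scale we use the observation of \cite{CKST19} that approximate cut values nearly determine a graph of degree a small multiple of $1/\e^2$.

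\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $d=\lfloor1/(1024\e^2)\rfloor\ge1$. Let $Q=2^J$ be the largest power of two with $4dQ^2\le n$. Then $Q\ge16$ and $J=\Omega(\log(2\e^2n))$. Fix a set $A$ of $a=\lfloor n/2\rfloor$ vertices. For each scale $j=1,\dots,J$ take $dQ$ new blocks of $2^j$ vertices, indexed by $[d]\times[Q]$. The blocks use at most $2dQ^2\le n/2$ vertices in total.

Choose greedily a code $\mathcal C\subseteq[Q]^{A\times[d]}$ with distance at least $ad/2$. It has size at least $Q^{ad}/(2^{ad}Q^{ad/2})\ge Q^{ad/4}$. A word $x$ is encoded at scale $j$ by joining each $u\in A$ to all vertices in the blocks $(i,x(u,i))$ of that scale, for $i\in[d]$. Let $x_1,\dots,x_J$ be independent uniform codewords, and let $G_j$ be the union of the encodings of $x_1,\dots,x_j$ at their respective scales. It has fewer than $2^{j+1}ad$ edges.

We claim that $(1\pm\e)$-approximations of the cuts of $G_j$ determine $x_j$. Consider the cuts given by the union of a set $A'\subseteq A$ and a set $B$ of blocks of scale $j$. Their values depend only on $x_j$, since every vertex of $A$ has the same fixed number of edges at lower scales.

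Let $x\ne x'$ be codewords, differing in $r_u\le d$ of the positions $(u,i)$. Let $\Delta_u(B)$ be the number of blocks of $B$ joined to $u$ under $x$, minus the same number under $x'$. For the best choice of $A'$, the two cut values differ by $2^j\sum_u|\Delta_u(B)|$. If $B$ is uniformly random, then $\Delta_u(B)$ is distributed as half the sum of $2r_u$ independent signs. Khintchine's inequality gives
\[
\expect|\Delta_u(B)|\ge\sqrt{r_u}/2\ge r_u/(2\sqrt d).
\]
So on some cut the values differ by at least $2^jad/(4\sqrt d)\ge8\e2^jad$. The approximation error on any cut is at most $2\e2^jad$. Hence only one codeword is consistent with the approximations, which proves the claim.

Insert the edges of $G_J$, and let $\Sigma$ be the resulting memory state. Let $\mathcal R$ be the random string of the algorithm. Given $\Sigma$, $\mathcal R$ and $x_{j+1},\dots,x_J$, we can delete the scales above $j$ and recover $x_j$ with probability at least $2/3$. By the chain rule and Fano's inequality, the entropy of $\Sigma$ is at least
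\[
\sum_{j=1}^JI(\Sigma;x_j\mid\mathcal R,x_{j+1},\dots,x_J)\ge J\Big(\frac23\log_2|\mathcal C|-1\Big)=\Omega(ndJ^2).\qedhere
\]
\end{proof}

\begin{thebibliography}{KLMMS14}\small
\bibitem[AG09]{AG09} K.~J. Ahn and S.~Guha. Graph sparsification in the semi-streaming model. \emph{ICALP}, 2009.
\bibitem[AGM12a]{AGM12a} K.~J. Ahn, S.~Guha and A.~McGregor. Analyzing graph structure via linear measurements. \emph{SODA}, 2012.
\bibitem[AGM12b]{AGM12b} K.~J. Ahn, S.~Guha and A.~McGregor. Graph sketches: sparsification, spanners, and subgraphs. \emph{PODS}, 2012.
\bibitem[AO15]{AO15} N.~Anari and S.~Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. \emph{FOCS}, 2015.
\bibitem[BBvH23]{BBvH23} A.~Bandeira, M.~Boedihardjo and R.~van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.}, 2023.
\bibitem[BJM23]{BJM23} N.~Bansal, H.~Jiang and R.~Meka. Resolving matrix Spencer conjecture up to poly-logarithmic rank. \emph{STOC}, 2023.
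\bibitem[BK96]{BK96} A.~Bencz\'ur and D.~Karger. Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time. \emph{STOC}, 1996.
\bibitem[BSS12]{BSS12} J.~Batson, D.~Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 2012.
\bibitem[BvH24]{BvH24} T.~Brailovskaya and R.~van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.}, 2024. arXiv:2201.05142.
\bibitem[CKL22]{CKL22} Y.~Chen, S.~Khanna and H.~Li. On weighted graph sparsification by linear sketching. \emph{FOCS}, 2022.
\bibitem[CKST19]{CKST19} C.~Carlson, A.~Kolla, N.~Srivastava and L.~Trevisan. Optimal lower bounds for sketching graph cuts. \emph{SODA}, 2019.
\bibitem[DMVZ20]{DMVZ20} D.~Doron, J.~Murtagh, S.~Vadhan and D.~Zuckerman. Spectral sparsification via bounded-independence sampling. arXiv:2002.11237, 2020.
\bibitem[DORS08]{DORS08} Y.~Dodis, R.~Ostrovsky, L.~Reyzin and A.~Smith. Fuzzy extractors: how to generate strong keys from biometrics and other noisy data. \emph{SIAM J. Comput.}, 2008.
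\bibitem[DS92]{DS92} J.-C. Deville and C.-E. S\"arndal. Calibration estimators in survey sampling. \emph{J. Amer. Statist. Assoc.}, 1992.
\bibitem[FHHP11]{FHHP11} W.~S. Fung, R.~Hariharan, N.~Harvey and D.~Panigrahi. A general framework for graph sparsification. \emph{STOC}, 2011.
\bibitem[GKP12]{GKP12} A.~Goel, M.~Kapralov and I.~Post. Single pass sparsification in the streaming model with edge deletions. arXiv:1203.4900, 2012.
\bibitem[HHR03]{HHR03} C.~Harrelson, K.~Hildrum and S.~Rao. A polynomial-time tree decomposition to minimize congestion. \emph{SPAA}, 2003.
\bibitem[HKP07]{HKP07} R.~Hariharan, T.~Kavitha and D.~Panigrahi. Efficient algorithms for computing all low $s$-$t$ edge connectivities and related problems. \emph{SODA}, 2007.
\bibitem[JST11]{JST11} H.~Jowhari, M.~Sa\u{g}lam and G.~Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. \emph{PODS}, 2011.
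\bibitem[KLMMS14]{KLMMS14} M.~Kapralov, Y.~T. Lee, C.~Musco, C.~Musco and A.~Sidford. Single pass spectral sparsification in dynamic streams. \emph{FOCS}, 2014.
\bibitem[KMM+20]{KMM20} M.~Kapralov, A.~Mousavifar, C.~Musco, C.~Musco, N.~Nouri, A.~Sidford and J.~Tardos. Fast and space efficient spectral sparsification in dynamic streams. \emph{SODA}, 2020.
\bibitem[KPS24]{KPS24} S.~Khanna, A.~Putterman and M.~Sudan. Near-optimal size linear sketches for hypergraph cut sparsifiers. \emph{FOCS}, 2024.
\bibitem[LMW26]{LMW26} H.~Lin, V.~Mirrokni and D.~Woodruff. Near-optimal space and time cut sparsification in turnstile streams. arXiv:2611.03604, 2026.
\bibitem[LNSW26]{LNSW26} Y.~P. Liu, H.-A. Nguyen, V.~Shah and D.~Woodruff. A nearly optimal min-cut algorithm for dynamic streams. arXiv:2610.34097, 2026.
\bibitem[NY19]{NY19} J.~Nelson and H.~Yu. Optimal lower bounds for distributed and streaming spanning forest computation. \emph{SODA}, 2019.
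\bibitem[R\"ac02]{Rac02} H.~R\"acke. Minimizing congestion in general networks. \emph{FOCS}, 2002.
\bibitem[RST14]{RST14} H.~R\"acke, C.~Shah and H.~T\"aubig. Computing cut-based hierarchical decompositions in almost linear time. \emph{SODA}, 2014.
\bibitem[SSS95]{SSS95} J.~Schmidt, A.~Siegel and A.~Srinivasan. Chernoff--Hoeffding bounds for applications with limited independence. \emph{SIAM J. Discrete Math.}, 1995.
\bibitem[SSV16]{SSV16} R.~Saptharishi, A.~Shpilka and B.~L. Volk. Efficiently decoding Reed--Muller codes from random errors. \emph{STOC}, 2016.
\bibitem[SY25]{SY25} P.~Sawettamalya and H.~Yu. A (very) nearly optimal sketch for $k$-edge connectivity certificates. arXiv:2510.16336, 2025.
\end{thebibliography}

\end{document}
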